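# Tails for all links: quasi-unipotence and the Garoufalidis–Vuong stability conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garoufalidis and Vuong conjectured that the quantum invariants of a knot, colored along a ray of dominant weights of a simple Lie algebra, stabilize to all orders. We prove this along arithmetic progressions for every link and every simple Lie algebra, and we show that the limiting series converge in the punctured unit disk. Progressions are necessary: the conjecture as literally stated fails for the knot $9_{46}$. The main step is to prove that the recurrences of quantum link invariants have quasi-unipotent monodromy.

## 1. Introduction

### 1.1 The problem

Let $\mathfrak g$ be a complex simple Lie algebra, with short roots of square length 2. Fix a framed oriented link in $S^3$ and dominant weights $\lambda_1,\dots,\lambda_l$, one for each component. Let $J_n$ be the Reshetikhin–Turaev invariant with colors $n\lambda_1,\dots,n\lambda_l$. Quantum integers are $[k]=(q^{k/2}-q^{-k/2})/(q^{1/2}-q^{-1/2})$. For a knot one may divide by the value of the unknot, and all our results hold in both normalizations.

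Write $\operatorname{ord}$ for the order at $q=0$. We have $J_n\ne0$, as one sees at $q=1$. By [Le],
$$\hat J_n:=q^{-\operatorname{ord}J_n}J_n\in\mathbb Z[q].$$
We write $x_m=O(q^{\kappa m})$ if $\operatorname{ord}x_m-\kappa m$ is bounded below as $m\to\infty$.

The sequence $(\hat J_n)$ is *c-stable* if there are Laurent series $\Phi_j(n,q)$ in $q$, whose coefficients are integer-valued quasi-polynomials in $n$, such that for every $k\geq0$
$$q^{-k(n+1)}\Big(\hat J_n-\sum_{j=0}^k\Phi_j(n,q)\,q^{j(n+1)}\Big)\longrightarrow0\quad q\text{-adically}.\tag{1.1}$$
The case $k=0$ asserts the existence of a *tail*.

**Conjecture** (Garoufalidis–Vuong [GV, Conjecture 1.5]). *For every knot, simple Lie algebra and dominant weight, $(\hat J_n)$ is c-stable.*

### 1.2 Previous results

- For $\mathfrak{sl}_2$, following a conjecture of Dasbach and Lin [DL], Armond [A] proved the case $k=0$ for adequate links. Garoufalidis and Lê [GL2] proved all orders for alternating links.
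- Garoufalidis and Vuong [GV] treated torus knots for Lie algebras of rank 2.
- For one-row colors, the case $k=0$ was proved by Yuasa [Y] for $\mathfrak{sl}_3$ and a class of adequate links, and by Berry, Guo, Higgins, Perez and Zaslow [B] for $\mathfrak{sl}_N$ and rational knots.
- Lee and van der Veen [LV] found knots whose leading $\mathfrak{sl}_2$ coefficient grows linearly in $n$. So polynomial dependence on $n$ cannot be avoided.
- For arbitrary knots and $\mathfrak g\neq G_2$, the sequence $J_n$ is $q$-holonomic [GL1, Theorem 6]. By [G], its degree is then eventually a quasi-polynomial, and each fixed coefficient of $\hat J_n$ eventually satisfies a linear recursion with constant coefficients. This allows exponential growth and does not give (1.1), even for $k=0$.

### 1.3 New results

**Theorem 1.** *For every link, every simple $\mathfrak g$ and all dominant weights, there are integers $r\ge1$, $d\ge0$ and series $\Phi_{i,k,j}\in\mathbb Z((q))$ such that, for $0\le i<r$ and every $N$,*
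$$\hat J_{rm+i}=\sum_{k=0}^{N-1}\ \sum_{j=0}^d\binom mj\,\Phi_{i,k,j}(q)\,q^{km}+O(q^{Nm}).$$
*Every $\Phi_{i,k,j}$ converges for $0<|q|<1$.*

Thus each subsequence $(\hat J_{rm+i})_m$ is c-stable, and the full sequence satisfies (1.1) for $k=0$. Every fixed coefficient of $\hat J_n$ is eventually a quasi-polynomial in $n$, with period dividing $r$ and degree at most $d$. For $\mathfrak{sl}_2$, stability along progressions had been predicted by Garoufalidis (see [GL2, §1]). Theorem 1 proves that prediction with the polynomial factors that [LV] forces.

No single $r$ works for all knots.

**Theorem 2.** *Let $p\ge2$. For $\mathfrak{sl}_2$, its fundamental weight, and one of the two mirror images of the pretzel knot $P(-3,2p-1,3)$, we have for even $m$*
$$\hat J_{pm}=\frac1{1-q}\sum_{j\in\mathbb Z}q^{pj^2+(p-2)j}-\frac{\epsilon\,q^{m+1}}{(1-q)^2}\sum_{j\in\mathbb Z}q^{pj^2+(p-1)j}+O(q^{2m}),$$
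*where $\epsilon=2$ if $p=2$ and $\epsilon=1$ otherwise. Hence $(\hat J_{rm})_m$ is not c-stable for any $r<p$. In particular, the literal conjecture fails for $P(-3,3,3)=9_{46}$.*

Garoufalidis, Radchenko and Wheeler [GRW, Definition 2.1] say that a $q$-difference equation has *quasi-unipotent monodromy* if the roots of the edge polynomials of its upper and lower Newton polygons are roots of unity times rational powers of $q$. They record the conjecture that all equations arising naturally in quantum topology have this property. We prove it for the Reshetikhin–Turaev link invariants.

**Theorem 3.** *For every link and every simple $\mathfrak g$, including $G_2$, the sequence $J_n$ is $q$-holonomic and its minimal recurrence has quasi-unipotent monodromy. In particular, this holds for the noncommutative $A$-polynomial of every knot.*

### 1.4 Method

Here, as in [GL2], the weights of the $R$-matrix state sum separate into a Gaussian and one-variable $q$-factorials, so the dependence on the color can be followed through the variable $q^n$. In [GL2] the sum is then controlled by a positivity property special to alternating diagrams.

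We apply the separation to recurrences instead of degrees, which makes the argument insensitive to cancellation. Positivity is replaced by the compactness argument of Bieri and Strebel [BS], carried out in a quantum torus (compare [BG]). It is applied to relations of Bernstein type (compare [S]).

Sections 2–4 prove Theorems 1 and 3 for a class of $q$-hypergeometric multisums. Section 5 shows that all quantum link invariants belong to this class. Section 6 proves Theorem 2.

## 2. Multisums

Put
$$\Bbbk=\bigcup_D\mathbb C(q^{1/D}),\qquad \Gamma=\{\zeta q^a:\ \zeta\text{ a root of unity},\ a\in\mathbb Q\}.$$
A *$\Gamma$-polynomial* is a monic polynomial, possibly $1$, with all its roots in $\Gamma$. On functions $\mathbb Z\to\Bbbk$ define
$$(Lf)(n)=f(n+1),\qquad (M^\beta f)(n)=q^{\beta n}f(n)\quad(\beta\in\mathbb Q).$$
Then $LM^\beta=q^\beta M^\beta L$.

Call $\phi:\mathbb Z\to\Bbbk$ *elementary* if it is annihilated by an operator $A(M)L-B(M)$, where $A$ and $B$ are finite products of factors $\gamma M^\beta$ and $1-\gamma M^{\beta'}$, with $\gamma\in\Gamma$ and $\beta'\ne0$. Translates of elementary functions are elementary.

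Let $H$ be the indicator function of $\mathbb Z_{\ge0}$. The functions
$$\gamma^xq^{cx^2}\ \ (\gamma\in\Gamma,\ c\in\mathbb Q),\qquad H(x),\qquad H(x)\,(q^d;q^d)_x^{\pm1}\ \ (d\geq1)$$
are elementary. For those involving $H$, multiply the obvious recurrence by $1-qM$ to cover $x=-1$.

A *term* on $\mathbb Z^e$ is a constant times a finite product $\prod_j\phi_j(\ell_j(y))$, where the $\phi_j$ are elementary and the $\ell_j$ are integral affine forms. By polarization, $q^{Q(y)}$ is a term for every rational polynomial $Q$ of degree at most 2.

A *range* is a family of sets
$$\Pi_y=\{k\in\mathbb Z^s:h_j(y,k)\ge0\text{ for all }j\},$$
given by finitely many integral affine forms $h_j$, such that the homogeneous inequalities $h_j(0,k)\ge h_j(0,0)$ have no nonzero real solution. Each $\Pi_y$ is finite, and it stays finite if the constant terms of the $h_j$ are changed.

A *multisum* is a finite sum of functions $y\mapsto\sum_{k\in\Pi_y}\tau(y,k)$, with $\tau$ a term. Directly from the definition, multisums are closed under:

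- sums and products;
- integral affine substitutions;
- summation over ranges;
- the automorphisms $q\mapsto q^a$ of $\Bbbk$, for $a\in\mathbb Q^\times$.

That such sums satisfy some recurrence goes back to Wilf and Zeilberger [WZ]. We need control of its edge polynomials.

## 3. Quasi-unipotence

In Sections 3 and 4 we identify sequences that agree for all large $n$. Put
$$R=\Bbbk[L^{\pm1}],\qquad\mathcal N(g)=\sum_{j\ge0}R\,M^{-j}g .$$

**Lemma 3.1.** *Let $\Gamma'$ be $\Gamma$ or $q^{\mathbb Q}$, and let $r\ge1$. Let $\Sigma'$ be the set of operators $s(L^r)$ with $s$ monic and all roots of $s$ in $\Gamma'$. If $\Sigma'^{-1}\mathcal N(g)$ is finitely generated over $\Sigma'^{-1}R$, then*
$$b(L^r)\,g=\sum_{j=1}^JM^ja_j(L^r)\,g\tag{3.1}$$
*for some $b(L^r)\in\Sigma'$ and some Laurent polynomials $a_j$.*

*Proof.* The ring $R$ is finite over $R_r=\Bbbk[L^{\pm r}]$, so $\Sigma'^{-1}\mathcal N(g)$ is a Noetherian $\Sigma'^{-1}R_r$-module. Hence for some $J$ and some $s(L^r)\in\Sigma'$,
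$$s(L^r)M^{-J}g\in\sum_{0\le j<J}R_rM^{-j}g .$$
Multiply by $M^J$ and use $M^Js(L^r)M^{-J}=s(q^{-rJ}L^r)$. ∎

Let $\Sigma$ be the set of $\Gamma$-polynomials in $L$.

**Proposition 3.2.** *If $f:\mathbb Z\to\Bbbk$ is a multisum, then $\Sigma^{-1}\mathcal N(f)$ is finitely generated over $\Sigma^{-1}R$.*

*Proof.* Since $\Sigma^{-1}R$ is Noetherian, the conclusion is preserved by sums. It also follows for $f$ if it holds after the substitution $q\mapsto q^D$. So we may assume that
$$f(n)=\sum_{k\in\mathbb Z^s}\prod_{j=1}^p\phi_j(\ell_j(n,k)),$$
where the $\ell_j$ are linear and the recurrences of the $\phi_j$ contain only integer powers of $M$. The inequalities of the range are included among the factors, as translates of $H$.

**Step 1: separating the variables.** Let $\nu=1+s+p$. On $\mathbb Z^\nu$, with coordinates $x=(n,k,z)$, put
$$\Psi(x)=\prod_j\phi_j(z_j).$$
This is a product of elementary functions, one for each coordinate $x_i$. The factors for $n$ and $k$ equal $1$.

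Let $W$ be the algebra spanned by the *monomials*
$$X^{(\alpha,\beta)}G(x)=q^{\beta\cdot x}G(x+\alpha),\qquad(\alpha,\beta)\in\mathbb Z^{2\nu}.$$
They satisfy $X^eX^{e'}=q^{\omega(e,e')}X^{e'}X^e$, where $\omega$ is the standard symplectic form.

We also use the coordinates $(n,k,y)$ on $\mathbb Z^\nu$, where $y_j=z_j-\ell_j(n,k)$. In these coordinates:

- let $Z_1,\dots,Z_\nu$ be the shift in $n$, the shifts in the $k_j$, and the multiplications by the $q^{y_j}$;
- let $Y_1,\dots,Y_\nu$ be the multiplications by $q^n$ and the $q^{k_j}$, and the inverse shifts in the $y_j$.

The $Z_i$ commute, the $Y_i$ commute, and $Z^vY^u=q^{u\cdot v}Y^uZ^v$. Up to powers of $q$, the monomials are exactly the operators $Y^uZ^v$ with $u,v\in\mathbb Z^\nu$.

For $G\in W\Psi$ put
$$(\pi G)(n)=\sum_kG(n,k,y=0).$$
This sum is finite by the definition of a range. We have $\pi(Z^vG)=L^{v_1}\pi G$ and $\pi(Y_1G)=M\pi G$.

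Set $f_u=\pi(Y^u\Psi)$. Then $M^{-j}f=f_{(-j,0,\dots,0)}$. It suffices to prove that $\Sigma^{-1}\sum_uRf_u$ is finitely generated.

**Step 2: one variable.** Let $\phi$ be one of the factors of $\Psi$, annihilated by $A(M)L-B(M)$. Give $M$ and $L$ real degrees, not both zero. The part of top degree of this operator is one of the following:

- a scalar times a single monomial;
- $\gamma M^jL+\gamma'M^{j'}$, with $\gamma,\gamma'\in\Gamma$;
- $A(M)L$ or $-B(M)$, when $\deg M=0$.

Multiply on the left by a suitable scalar and inverse monomial. We obtain
$$b(X)\phi=(\text{a combination of monomials of negative degree})\,\phi.\tag{3.2}$$
Here $b$ is a $\Gamma$-polynomial and $X$ is a primitive monomial of degree zero. If there is no such monomial, then $b=1$.

**Step 3: a relation for every direction.** We claim that for each $\xi\in\mathbb R^\nu\setminus0$ there is a relation
$$b(Z^v)\Psi=\sum_{w\in E}Y^wc_w(Z)\Psi,\qquad v\cdot\xi\ne0,\qquad w\cdot\xi<0\ \text{ for all }w\in E.\tag{3.3}$$
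Here $b$ is a $\Gamma$-polynomial, $v\in\mathbb Z^\nu$, the set $E$ is finite, and the $c_w$ are Laurent polynomials.

Let $\iota(v)\in\mathbb Z^{2\nu}$ be the exponent of the monomial $Z^v$, and extend $\iota$ linearly over $\mathbb R$. Grade $W$ by $\deg X^e=\omega(\iota\xi,e)$. Then $\deg Y^uZ^v=\xi\cdot u$.

Write $\iota\xi=(\eta_1,\dots,\eta_\nu)$, where $\eta_i\in\mathbb R^2$ is the component belonging to the original coordinate $x_i$. If $\eta_i\ne0$, a monomial in the $i$-th variable has degree zero exactly when its exponent lies on the line $\mathbb R\eta_i$.

Suppose that some $\eta_i$ spans an irrational line. Then (3.2) gives $\Psi\in W_{<0}\Psi$. This is (3.3) with $b=1$ and any $v$ such that $v\cdot\xi\ne0$.

Otherwise, $\iota^{-1}(\mathbb R\eta_1\oplus\dots\oplus\mathbb R\eta_\nu)$ is a rational subspace containing $\xi$. It therefore contains an integer vector $v$ with $v\cdot\xi\ne0$. Up to a power of $q$,
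$$Z^v=\prod_{\eta_i\ne0}X_i^{m_i},\qquad m_i\in\mathbb Z,$$
where $X_i$ is the monomial of (3.2) for the $i$-th variable.

The $X_i$ commute and act invertibly on $W_{\le0}\Psi/W_{<0}\Psi$. By (3.2), the class of $\Psi$ generates under the $X_i^{\pm1}$ a finite-dimensional space, on which all eigenvalues of each $X_i$ lie in $\Gamma$. Since $\Gamma$ is a group, the same holds for $Z^v$. Thus $b(Z^v)\Psi\in W_{<0}\Psi$ for some $\Gamma$-polynomial $b$. This proves (3.3).

**Step 4: compactness.** The conditions on $\xi$ in (3.3) are open. Hence there are finitely many such relations and an $\varepsilon>0$ with the following property. For every unit vector $\xi$, one of the relations satisfies $|v\cdot\xi|\ge\varepsilon$, and $w\cdot\xi\le-\varepsilon$ for all $w\in E$.

Given $u\in\mathbb Z^\nu\setminus0$, take this relation for $\xi=u/|u|$ and apply $\pi Y^u$. We get
$$b(q^{-u\cdot v}L^{v_1})\,f_u\in\sum_{w\in E}Rf_{u+w}.$$
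Let $|u|$ be large. Then
$$|u+w|^2\le|u|^2-2\varepsilon|u|+|w|^2<|u|^2 .$$
If $v_1\ne0$, the coefficient of $f_u$ is a unit of $R$ times an element of $\Sigma$. If $v_1=0$, it is a constant, and this constant is nonzero because $|u\cdot v|\ge\varepsilon|u|$ is large. In both cases it is invertible in $\Sigma^{-1}R$.

By induction on $|u|^2$, the $f_u$ with $u$ in a fixed ball generate $\Sigma^{-1}\sum_uRf_u$. ∎

Every $\Gamma$-polynomial in $L$ divides a $\Gamma$-polynomial in $L^r$. So every multisum sequence satisfies (3.1) with $\Gamma'=\Gamma$, for every $r$. In particular, it is $q$-holonomic.

Let $P=\sum_ia_i(M)L^i$ be the minimal recurrence of a multisum $f$. That is, $P$ generates the annihilator of $f$ in $\Bbbk(M)[L^{\pm1}]$, and its denominators have been cleared. For $c\in\mathbb Q$ put
$$P_c=q^{-cn^2}\circ P\circ q^{cn^2}=\sum_iq^{ci^2}a_i(M)M^{2ci}L^i .$$
Write its term of lowest order in $M$ as $M^\beta e_c(L)$. For all but finitely many $c$, the polynomial $e_c$ is a monomial. The remaining $e_c$ are the *lower edge polynomials* of $P$. The *upper* ones are defined by the terms of highest order.

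**Corollary 3.3.** *All nonzero roots of the upper and lower edge polynomials of $P$ lie in $\Gamma$.*

*Proof.* Choose $r$ with $2cr\in\mathbb Z$. The multisum $q^{-cn^2}f$ is annihilated by an operator $Q=b(L^r)-\sum_{j\ge1}M^ja_j(L^r)$ as in (3.1).

The twist $Q_{-c}$ annihilates $f$ and involves only integer powers of $M$. So $s(M)Q_{-c}=P'P$ for some nonzero polynomial $s$ and some $P'\in\Bbbk[M,L^{\pm1}]$. Then $s(M)Q=P'_cP_c$. Comparing lowest terms in $M$ shows that $e_c(L)$ divides $b(L^r)$ in $R$.

For the upper edges, apply $q\mapsto q^{-1}$. ∎

## 4. Stability

We first isolate the quadratic growth rate. The next lemma is a weak form of the degree theorem of [G]. We give a direct proof in the style of the Poincaré–Perron theorem.

**Lemma 4.1.** *Let $h(m)\in\mathbb C((q^{1/D}))$ be $q$-holonomic and not eventually zero. There are $c\in\mathbb Q$ and $C>0$ such that $q^{-cm^2}h(m)$ is $O(q^{-Cm})$ but not $O(q^{Cm})$.*

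*Proof.* Let $\sum_{i=0}^da_i(q^m)h(m+i)=0$ with $a_0a_d\ne0$. Enlarge $D$ so that the field contains the coefficients. For $a_i\neq 0$ and large $m$ we have $\operatorname{ord}a_i(q^m)=\alpha_im+\beta_i$, with $\alpha_i\in\mathbb Z$.

The solutions form a $d$-dimensional space $V$. Put $\psi(m)=cm^2+Cm$, and let $V(c,C)$ consist of the solutions for which $\operatorname{ord}h-\psi$ is bounded below. We have
$$\operatorname{ord}a_i(q^m)+\psi(m+i)-\psi(m)=(\alpha_i+2ci)\,m+(\beta_i+ci^2+Ci).$$

Suppose that one of these affine functions of $m$, with index $i_0=i_0(c,C)$, is eventually strictly smaller than the others. Fix a large $m_0$ and prescribe $h(m_0),\dots,h(m_0+i_0-1)$. Solving the recurrence for $h(m+i_0)$, for all $m\ge m_0$, defines a strict contraction for the complete norm $\sup_m\exp(\psi(m)-\operatorname{ord}h(m))$. It has a unique fixed point. Hence $\dim V(c,C)=i_0$.

Let $c_1<\dots<c_k$ be the values of $c$ at which $\min_i(\alpha_i+2ci)$ is attained more than once. They are rational. For large $C$, the index $i_0(c_j,-C)$ is the largest minimizer and $i_0(c_j,C)$ is the smallest. Comparing dimensions gives
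$$V=V(c_1,-C)\supset V(c_1,C)=V(c_2,-C)\supset\dots\supset V(c_k,C)=0 .$$
So $h\in V(c_j,-C)\setminus V(c_j,C)$ for some $j$. ∎

**Proposition 4.2.** *Let $f$ be a multisum sequence such that, for large $n$, $f(n)\ne0$ and $\hat f(n):=q^{-\operatorname{ord}f(n)}f(n)\in\mathbb Z[q]$. Then the conclusion of Theorem 1 holds for $\hat f$.*

*Proof.* **Step 1: removing roots of unity.** By Corollary 3.3 there is an $r$ such that $\lambda^r\in q^{\mathbb Q}$ for every nonzero root $\lambda$ of every $e_c$. Take $\Sigma'$ as in Lemma 3.1, with $\Gamma'=q^{\mathbb Q}$.

Let $c\in\mathbb Q$ and $g=q^{-cn^2}f$. The equation $P_cg=0$ gives integers $D,J$ such that
$$e_c(q^{k/D}L)\,M^{-k/D}g\in\sum_{j=1}^JR\,M^{(j-k)/D}g\qquad(k\ge1).$$
Each $e_c(q^{k/D}L)$ is invertible in $\Sigma'^{-1}R$. So $\Sigma'^{-1}\mathcal N(g)$ lies in the module generated by the $M^{j/D}g$ with $0\le j<J$. By Lemma 3.1, $g$ satisfies (3.1) with all roots of $b$ in $q^{\mathbb Q}$.

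Now fix $i$ and apply Lemma 4.1 to the multisum $m\mapsto f(rm+i)$. Its values lie in a single field $\mathbb C(q^{1/D})$, because it satisfies a recurrence. We find $c\in\mathbb Q$ and an integer $C$ such that $u(m)=q^{-c(rm+i)^2}f(rm+i)$ satisfies
$$\operatorname{ord}u(m)\ge-Cm\ \text{ for large }m,\qquad u(m)\ne O(q^{Cm}).\tag{4.1}$$
Restricting (3.1) to $n=rm+i$ gives a relation in the variable $m$:
$$b(L)u=\sum_{j=1}^JM^ja_j(L)u,\qquad\text{with all roots of }b\text{ in }q^{\mathbb Q}.\tag{4.2}$$
Choose $t=q^{1/D}$ so that all values, coefficients and roots lie in $\mathbb C(t)$. The $u(m)$ are then Laurent polynomials in $t$.

**Step 2: an analytic bound.** Call $\rho\in(0,1)$ *good* if no nonzero coefficient in (4.2) has a zero or pole on the circle $|t|^D=\rho$. All but finitely many $\rho$ are good. Fix one, and let $\|\cdot\|$ be the supremum norm on its circle. We claim that $\|u(m)\|$ grows at most exponentially.

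Solving (4.2) for the highest shift of $u$ that occurs gives
$$\limsup_m m^{-2}\log\|u(m)\|\le\tfrac J2\log(1/\rho).$$
Apply the maximum principle to the polynomials $q^{Cm}u(m)$. It allows us to replace $\rho$ on the right by any good $\rho'\in(\rho,1)$. So the limsup is at most $0$.

Next solve (4.2) for the leading term of $b$. For suitable constants $C_1,C_2,e$, the numbers $x_m=\|u(m)\|/C_1^m$ satisfy
$$x_m\le\tfrac12\max_{1\le j\le e}x_{m-j}+C_2\rho^m\max_{|j|\le e}x_{m+j}.$$
Call $m$ a *record* if $x_m\ge x_k$ for all $k<m$. By this inequality, a large record $m$ is followed by a record $m'\in(m,m+e]$ with $x_{m'}\ge\rho^{-m/2}x_m$. If $(x_m)$ were unbounded, there would be arbitrarily large records, and iteration would give $\limsup m^{-2}\log x_m>0$. This contradiction proves the claim.

**Step 3: the expansion.** Let $\mathcal O\subset\mathbb C((t))$ be the ring of series that converge for $0<|q|<\rho$ and extend continuously to $|q|=\rho$. Fix an irrational $\kappa>0$. Call a sequence in $\mathcal O$ *small* if it is $O(q^{\kappa m})$ and its norm is at most a constant times $\rho^{\kappa m}$.

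Let $\mathcal A$ be the ring generated by $M$, $L^{\pm1}$, $\mathbb C[t^{\pm1}]$ and the coefficients of (4.2). Then $b(L)\mathcal Au\subset M\mathcal Au$. Since $b(q^{-j}L)M^j=M^jb(L)$, we obtain
$$B_N(L)u\in M^N\mathcal Au,\qquad\text{where }B_N(L)=\prod_{j=0}^{N-1}b(q^{-j}L).$$
By (4.1) and Step 2, the sequence of Laurent polynomials $B_N(L)u$ is small for large $N$.

Let $\lambda=q^a$ be a root of $B_N$. Every small sequence $x$ equals $(L-\lambda)y$ for a small sequence $y$, namely
$$y(m)=-\sum_{k\ge m}\lambda^{m-1-k}x(k)\quad\text{if }a<\kappa,\qquad y(m)=\sum_{m_0\le k<m}\lambda^{m-1-k}x(k)\quad\text{if }a>\kappa.$$
The infinite sum converges both $t$-adically and in norm. The two limits agree by the maximum principle.

Applying this to each linear factor of $B_N$, we see that $u$ differs by a small sequence from a sequence in $\mathcal O$ annihilated by $B_N(L)$. Differences of distinct roots of $B_N$ are units of $\mathcal O$, and each root has multiplicity at most $\deg b$. Therefore
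$$u(m)=\sum_{a<\kappa}p_a(m)\,q^{am}+O(q^{\kappa m}).\tag{4.3}$$
The sum is over finitely many $a\in\frac1D\mathbb Z$, and $p_a\in\mathcal O[m]$ has degree less than $\deg b$.

**Step 4: normalization.** For a nonzero $p\in\mathbb C((t))[m]$, the order of $p(m)$ is constant for large $m$. So the $p_a$ in (4.3) are unique. They depend neither on $\kappa$ nor on $\rho$, and hence their coefficients converge for $0<|q|<1$.

By (4.1), some $p_a$ is nonzero. If $a_0$ is the least such index, then $\operatorname{ord}u(m)=a_0m+\text{const}$ for large $m$.

Divide (4.3) by $q^{\operatorname{ord}u(m)}$ and split $m$ into classes modulo $D$, using one $D$ for all $i$. After replacing $r$ by $rD$, we obtain
$$\hat f(rm+i)=\sum_{0\le k<N}\Phi_{i,k}(m,q)\,q^{km}+O(q^{Nm}),$$
where the $\Phi_{i,k}$ are polynomials in $m$ of bounded degree.

It remains to prove integrality. The coefficient of $q^x$ in $\Phi_{i,k}(m,q)$ is a polynomial in $m$. For large $m$, it equals the coefficient of $q^x$ in
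$$q^{-km}\Big(\hat f(rm+i)-\sum_{j<k}\Phi_{i,j}(m,q)q^{jm}\Big),$$
and this series lies in $\mathbb Z((q))$ by induction on $k$. So the polynomial vanishes if $x\notin\mathbb Z$. Otherwise it is an integer combination of the $\binom mj$. ∎

## 5. Quantum link invariants are multisums

We follow [GL1] in using PBW bases and Verma modules. We avoid the structure constants of the PBW basis, which were the obstacle for $G_2$ [GL1, Remark 7.1].

We use the conventions of [J], with parameter $v=q^{1/2}$. Let $U=U^-U^0U^+$ be the quantum group over $\Bbbk$, with Cartan matrix $(a_{ij})$. Put
$$v_i=v^{(\alpha_i,\alpha_i)/2},\qquad\{a\}_i!=\prod_{k=1}^a(v_i^k-v_i^{-k}).$$
The functions $H(a)(\{a\}_i!)^{\pm1}$ are terms. Divided powers $E_i^{(a)},F_i^{(a)}$ are zero for $a<0$. Weights are regarded as integer vectors in the basis of fundamental weights.

We use the following standard facts [J, Chapters 4–8], [Lu, §§3.1 and 37.1].

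**(U1) Commutation.** For $i\ne j$, $E_i$ commutes with $F_j$. With $c=2s-a-b$,
$$E_i^{(a)}F_i^{(b)}=\sum_{0\le k\le s\le\min(a,b)}\frac{(-1)^kv_i^{(s-2k)(c-(s-1)/2)}}{\{k\}_i!\,\{s-k\}_i!}\,F_i^{(b-s)}K_i^{s-2k}E_i^{(a-s)}.$$
This is the usual formula, with its Cartan factor expanded by the $q$-binomial theorem.

**(U2) Lusztig's automorphisms.** We have $T_iK_j=K_jK_i^{-a_{ij}}$ and
$$T_iE_i^{(a)}=(-1)^av_i^{-a(a-1)}F_i^{(a)}K_i^a,\qquad T_iF_i^{(a)}=(-1)^av_i^{a(a-1)}K_i^{-a}E_i^{(a)}.$$
For $j\neq i$, with sums over $k,k'\geq0$ such that $k+k'=-a_{ij}a$,
$$T_iE_j^{(a)}=\sum(-v_i)^{-k}E_i^{(k')}E_j^{(a)}E_i^{(k)},\qquad T_iF_j^{(a)}=\sum(-v_i)^{k}F_i^{(k)}F_j^{(a)}F_i^{(k')}.$$

**(U3) The Hopf pairing.** It satisfies $(yy',x)=(y\otimes y',\Delta x)$, where
$$\Delta E_i^{(a)}=\sum_{k=0}^av_i^{k(a-k)}E_i^{(a-k)}K_i^k\otimes E_i^{(k)}.$$
For homogeneous $y\in U^-$ and $x\in U^+$ we have $(y,xK_\mu)=(y,x)$, and this vanishes unless the weights are opposite. Moreover, $(F_i^{(a)},E_i^{(a)})=1/c_i(a)$, where
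$$c_i(a)=(-1)^av_i^{-a(a-1)/2}\{a\}_i!\,.$$

**(U4) PBW bases and the braiding.** Fix a reduced word $s_{i_1}\cdots s_{i_N}$ for the longest element $w_0$, with associated positive roots $\beta_1,\dots,\beta_N$. Put
$$F_{\beta_j}^{(a)}=T_{i_1}\cdots T_{i_{j-1}}F_{i_j}^{(a)},\qquad F_{\mathbf m}=F_{\beta_N}^{(m_N)}\cdots F_{\beta_1}^{(m_1)},\qquad c_{\mathbf m}=\prod_jc_{i_j}(m_j),$$
and define $E_{\beta_j}^{(a)}$ and $E_{\mathbf m}$ in the same way. The $F_{\mathbf m}$ and the $c_{\mathbf m}E_{\mathbf m}$ are dual bases of $U^-$ and $U^+$ [J, 8.29–8.30].

The braiding is the composite of the flip, the scalar $v^{-(\mu,\mu')}$ on a pair of weight spaces, and $\Theta=\sum c_{\mathbf m}F_{\mathbf m}\otimes E_{\mathbf m}$. The inverse of $\Theta$ has the same form, with the root vectors in the opposite order and $c_i(a)$ replaced by $v_i^{a(a-1)/2}\{a\}_i!$.

A *word family* is a finite sum of functions $\mathbb Z^e\to U$ of the form
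$$y\mapsto\sum_{k\in\Pi_y}\tau(y,k)\,G_1(\ell_1(y,k))\cdots G_p(\ell_p(y,k)).$$
Here $\Pi$ is a range, $\tau$ is a term, and the $\ell_j$ are integral affine forms. Each *letter* $G_j(a)$ is one of $E_i^{(a)}$, $F_i^{(a)}$, $K_i^a$. The length $p$ does not depend on $y$. An *$F$-family* uses only $F$-letters, and an *$E$-family* only $E$-letters.

Word families are closed under products and under substituting a word family for a letter. By (U2) they are closed under the $T_i$. So $E_{\mathbf m}$, $F_{\mathbf m}$ and their reversed versions are word families.

**Lemma 5.1.**

1. *A word family with values in $U^-$ is an $F$-family. One with values in $U^+$ is an $E$-family.*
2. *Let $1_\nu$ be the highest weight vector of the Verma module $\mathcal M_\nu$. For every word family $u(y)$ there is an $F$-family $u'(y,\nu)$ with $u(y)1_\nu=u'(y,\nu)1_\nu$.*
3. *The pairing of an $F$-family with an $E$-family is a multisum.*

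*Proof.* Moving a $K$-letter past another letter multiplies a word by a term. Applying (U1) to an adjacent pair lowers by one the number of pairs in which an $E$-letter precedes an $F$-letter. So every word family can be rewritten with its letters in the order $F$, $K$, $E$.

For (1), apply the counit to the other two factors of the triangular decomposition. This replaces $K$-letters by $1$ and the unwanted divided powers by $\delta_{a,0}=H(a)H(-a)$. For (2), apply the ordered words to $1_\nu$.

For (3), suppose the $F$-word has $p$ letters. Apply the $p$-fold coproduct to the $E$-word, and move the $K$-letters to the right in each tensor factor. By (U3), we are reduced to pairing a single $F_i^{(a)}$ with an $E$-word. This pairing vanishes unless all letters other than $E_i$ have exponent $0$ and the exponents $b_k$ of the $E_i$-letters add up to $a$. In that case it equals $c_i(a)^{-1}\{a\}_i!/\prod_k\{b_k\}_i!$. So it is a term. ∎

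For a weight module $V$ and $u\in U$, let $\operatorname{tr}_\mu(u|V)$ be the trace of the block of $u$ that maps the weight space $V[\mu]$ to itself. Let $V_\lambda$ be the simple module of dominant highest weight $\lambda$.

**Lemma 5.2.** *For a word family $u(y)$, the function $(y,\lambda,\mu)\mapsto\operatorname{tr}_\mu(u(y)|V_\lambda)$ agrees with a multisum for dominant $\lambda$.*

*Proof.* By Lemma 5.1(2), write $u(y)F_{\mathbf m}1_\nu=u'(y,\mathbf m,\nu)1_\nu$. By (U4),
$$\operatorname{tr}_\mu(u(y)|\mathcal M_\nu)=\sum_{\mathbf m\ge0,\ \sum m_j\beta_j=\nu-\mu}c_{\mathbf m}\,\big(u'(y,\mathbf m,\nu),E_{\mathbf m}\big).$$
This is a multisum by Lemma 5.1(1) and (3).

The functional $\operatorname{tr}_\mu(u|\,\cdot\,)$ is additive on short exact sequences. In category $\mathcal O$, characters determine composition multiplicities. So the Weyl character formula gives
$$\operatorname{tr}_\mu(u|V_\lambda)=\sum_w\operatorname{sgn}(w)\operatorname{tr}_\mu(u|\mathcal M_{w(\lambda+\varrho)-\varrho}),$$
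where $w$ runs over the Weyl group and $\varrho$ is the Weyl vector. ∎

**Proposition 5.3.** *The invariant of a link, as a function of its dominant colors $(\lambda_1,\dots,\lambda_l)$, agrees with a multisum.*

*Proof.* Present the link as a braid closure. Up to framing factors $v^{\pm(\lambda,\lambda+2\varrho)}$, the invariant is the quantum trace of the braid. Expand this trace as a sum over the following data.

- At the bottom of each strand of color $\lambda$, choose a weight $\mu$ such that $\lambda-\mu$ and $\mu-w_0\lambda$ lie in the real cone of positive roots.
- At each crossing, choose a summand $\mathbf m\ge0$ of $\Theta^{\pm1}$ with $\operatorname{ht}(\sum m_j\beta_j)\le\operatorname{ht}(\lambda-w_0\lambda)$, where $\lambda$ is the color of one of the two strands. The other summands act by zero.

These inequalities define a range. The weight on every arc is a linear function of the chosen data. So the Cartan factors, pivotal factors, framing factors and coefficients of $\Theta^{\pm1}$ are terms. So are the Kronecker deltas that match the weights at the top and bottom.

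What remains is one factor $\operatorname{tr}_\mu(u|V_\lambda)$ for each component, where $u$ is the product of the PBW monomials met along that component. Lemma 5.2 applies. ∎

The reciprocal of the quantum dimension of $V_\lambda$ is also a term. Indeed, it factors into monomials and expressions $1/(1-q^x)=(q;q)_{x-1}/(q;q)_x$ with $x\ge1$.

**Proof of Theorems 1 and 3.** By Proposition 5.3, the sequence $J_n$ agrees with a multisum for $n\ge0$, in either normalization. Apply Proposition 4.2 and Corollary 3.3. ∎

## 6. Proof of Theorem 2

Put
$$\langle x_1,\dots,x_k\rangle=\frac{[x_1+\dots+x_k+1]!}{[x_1]!\cdots[x_k]!},$$
with value $0$ if some $x_i<0$. Its order is $-\frac12\big(\sum_ix_i+\sum_{i<j}x_ix_j\big)$.

We use the standard fusion formula for a three-strand pretzel knot ([MV]; see also [LV, §2]). Up to a factor $(\pm1)^n$ and a power of $q$, the invariant $J_n$ equals
$$\sum_{a,b,c}(-1)^{a+b+c}\,q^{\frac12((2p-1)(b^2+b)+3(c^2+c)-3(a^2+a))}\,[2a+1][2b+1][2c+1]\,\frac{S^2}{\theta\,\theta_a\theta_b\theta_c}.\tag{6.1}$$
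This formula fixes our choice of mirror image. The sum is over $0\le a,b,c\le n$ satisfying the triangle inequalities. With $\sigma=a+b+c$,
$$\theta=\langle \sigma-2a,\ \sigma-2b,\ \sigma-2c\rangle,\qquad\theta_x=\langle x,x,n-x\rangle,$$
$$S=\sum_z(-1)^z\langle z-\sigma,\ z-n-a,\ z-n-b,\ z-n-c,\ n+a+b-z,\ n+a+c-z,\ n+b+c-z\rangle .$$

**Orders of the summands.** Passing from a nonzero summand $z$ of $S$ to a nonzero summand $z+1$ changes the order by $1-(3n+2\sigma-3z)\le-2$. So the last summand determines $\operatorname{ord}S$. If $a\ge b,c$, it is the summand $z=n+b+c$, and
$$2\operatorname{ord}S=-n\sigma+2a^2-2a(b+c)+b^2+c^2-n-b-c,$$
$$-\operatorname{ord}(\theta\theta_a\theta_b\theta_c)=\tfrac32n+(n+1)\sigma-a^2-b^2-c^2+ab+bc+ca .$$
Adding these gives
$$\operatorname{ord}\frac{S^2}{\theta\theta_a\theta_b\theta_c}=\frac n2+a+(a-b)(a-c)\qquad(a\ge b,c).$$
By symmetry, this order is always at least $\frac n2+\max(a,b,c)$.

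Write the order of a summand of (6.1) as $\frac n2+\Omega$. If $a<\max(b,c)$, then
$$\Omega\ge\tfrac32(b^2+b+c^2+c-a^2-a)-b-c\ge0 .$$
If $a\ge b,c$, put $e=b+c-a\ge0$. Then
$$\Omega=(p-1)(b^2+b)+c^2+c-a^2-2a+\binom e2\ \ge\ \frac{p-1}p(a+e+1)^2-(a+1)^2-C.$$
The inequality is Cauchy–Schwarz, and $C$ depends only on $p$.

Let $n=pm$ and $\Omega_0=-pm^2-2m$. These bounds show that, for a constant $C'$,
$$\Omega\ge\Omega_0+2m-C'\qquad\text{unless }a=b+c=n .$$

**The remaining summands.** For these, write $b=m+j$ and $c=(p-1)m-j$. The sign is $+1$, and
$$\Omega=\Omega_0+Q(j),\qquad Q(j)=pj^2+(p-2)j\ge2j^2 .$$
The sum $S$ has only one nonzero summand, $z=2n$. Write $(q)_k=(q;q)_k$. After division by $q^{n/2+\Omega_0}$, the summand of (6.1) is
$$q^{Q(j)}\,\frac{1-q^{2n+1}}{1-q}\cdot\frac{(q)_{2b+1}(q)_{2c+1}(q)_n^2}{(q)_b(q)_c(q)_{n+b+1}(q)_{n+c+1}}.$$

Since $(q)_k=(q;q)_\infty/(q^{k+1};q)_\infty$, the last fraction is congruent to
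$$1-\frac{q^{b+1}+q^{c+1}}{1-q}\pmod{q^{2\min(b,c)}}.$$
Moreover, $Q(j)+2\min(b,c)\ge 2j^2+2m-2|j|\ge2m$.

Now sum over $j$. Extending the sum to all $j\in\mathbb Z$ changes it by $O(q^{2m})$. If $p=2$, the terms $q^{b+1}$ and $q^{c+1}$ contribute equally. If $p\ge3$, the terms $q^{c+1}$ contribute $O(q^{2m})$. This gives the formula of Theorem 2.

**Failure of c-stability.** Suppose that $(\hat J_{rm})_m$ is c-stable, and let $n$ run over the multiples of $2pr$. Each coefficient of $\Phi_0$ is a quasi-polynomial that is eventually constant on these $n$, and hence constant on them. So for these $n$,
$$\Phi_0=\frac1{1-q}\sum_jq^{Q(j)}.$$
The case $k=1$ of (1.1) gives $\hat J_n-\Phi_0=O(q^{n/r})$. But our formula shows that this difference has order exactly $n/p+1$ for large $n$. Therefore $r\ge p$.

Dividing by the value of the unknot multiplies $\hat J_n$ by $(1-q)/(1-q^{n+1})$, which does not affect this conclusion. ∎

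## References

- [A] C. Armond, *The head and tail conjecture for alternating knots*, Algebr. Geom. Topol. 13 (2013), 2809–2826.
- [B] E. Berry, R. Guo, J. A. Higgins, E. Perez, H. Zaslow, *Rational knots, quivers, and tails of colored HOMFLY-PT polynomials*, arXiv:2611.11685.
- [BG] C. J. B. Brookes, J. R. J. Groves, *Modules over crossed products of a division ring by a free abelian group I*, J. Algebra 229 (2000).
- [BS] R. Bieri, R. Strebel, *Valuations and finitely presented metabelian groups*, Proc. London Math. Soc. 41 (1980), 439–464.
- [DL] O. Dasbach, X.-S. Lin, *On the head and the tail of the colored Jones polynomial*, Compos. Math. 142 (2006).
- [G] S. Garoufalidis, *The degree of a q-holonomic sequence is a quadratic quasi-polynomial*, Electron. J. Combin. 18 (2011); arXiv:1005.4580.
- [GL1] S. Garoufalidis, T. T. Q. Lê, *The colored Jones function is q-holonomic*, Geom. Topol. 9 (2005), 1253–1293.
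- [GL2] S. Garoufalidis, T. T. Q. Lê, *Nahm sums, stability and the colored Jones polynomial*, Res. Math. Sci. 2 (2015); arXiv:1112.3905.
- [GRW] S. Garoufalidis, D. Radchenko, C. Wheeler, *Real quadratic fields and finite quantum dilogarithms II: traces of quantum modular cocycles*, arXiv:2611.12257.
- [GV] S. Garoufalidis, T. Vuong, *A stability conjecture for the colored Jones polynomial*, Topology Proc. 49 (2017); arXiv:1310.7143.
- [J] J. C. Jantzen, *Lectures on Quantum Groups*, Amer. Math. Soc., 1996.
- [Le] T. T. Q. Lê, *Integrality and symmetry of quantum link invariants*, Duke Math. J. 102 (2000), 273–306.
- [Lu] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.
- [LV] C. R. S. Lee, R. van der Veen, *Colored Jones polynomials without tails*, arXiv:1806.04565.
- [MV] G. Masbaum, P. Vogel, *3-valent graphs and the Kauffman bracket*, Pacific J. Math. 164 (1994), 361–381.
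- [S] C. Sabbah, *Systèmes holonomes d'équations aux q-différences*, in *D-modules and Microlocal Geometry*, de Gruyter, 1993.
- [WZ] H. Wilf, D. Zeilberger, *An algorithmic proof theory for hypergeometric (ordinary and "q") multisum/integral identities*, Invent. Math. 108 (1992), 575–633.
- [Y] W. Yuasa, *The zero stability for the one-row colored $\mathfrak{sl}_3$ Jones polynomial*, arXiv:2007.15621.
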